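# Every Sidon set is a finite union of quasi-independent sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Λ be a subset of an abelian group. Suppose that every finite A ⊆ Λ has a subset of size at least δ|A| whose subset sums are distinct. We prove that Λ is a union of at most C/δ sets with distinct subset sums, where C is an absolute constant. We also prove that a Sidon set (in the sense of harmonic analysis) with Sidon constant S, not containing 0, is a union of at most CS² such sets. This solves Pisier's decomposition problem, in the integers and in every other discrete abelian group. In torsion-free groups, every Sidon set is moreover a finite union of sets with Sidon constants arbitrarily close to 1.

## 1. Introduction

Let Γ be a discrete abelian group and G its compact dual. For a ∈ Γ, let $\chi_a$ be the corresponding character of G. Integrals are taken with respect to Haar probability measure unless stated otherwise.

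A set Λ ⊆ Γ is *Sidon* if there is a constant S such that
$$\sum_a |c_a|\le S\,\Big\|\sum_a c_a\chi_a\Big\|_\infty$$
for all finitely supported complex families $(c_a)_{a\in\Lambda}$. The least such S is the *Sidon constant*.

A set is *m-independent* if its distinct elements satisfy no nontrivial relation $\sum x_a a=0$ with integer coefficients $|x_a|\le m$. A 1-independent set is called *quasi-independent*, or *dissociated*. Equivalently, its finite subset sums are distinct.

Finite unions of quasi-independent sets are Sidon, by the classical Riesz product argument and Drury's union theorem [4]. Pisier [15] proved that Λ ⊆ Γ∖{0} is Sidon if and only if, for some δ > 0,

> **(P<sub>δ</sub>)** every finite A ⊆ Λ has a quasi-independent subset of size at least δ|A|.

Pisier's problem asks whether every such set is a finite union of quasi-independent sets. For its combinatorial formulation see also [1, 5].

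### Previous results

- The answer is positive in groups of prime exponent (Malliavin-Brameret and Malliavin [12]) and of squarefree exponent (Bourgain [2]).
- Lewko [11] recently extended this to all groups of bounded exponent. For exponent $p^s$ he obtains $\lceil s\log_2p/\delta\rceil$ pieces. He describes the case Γ = ℤ as "perhaps the most well-known open problem in the subject".
- In arbitrary groups, Bourgain [2] showed that relations of any fixed bounded *length* can be eliminated by a finite partition. For relations of all lengths, greedy removal gives $O(\delta^{-1}\log n)$ pieces for a set of n ≥ 2 elements.
- In torsion-free groups, Hare and Yang [8] showed that finite subsets of a Sidon set contain proportional subsets that are m-independent, or that have Sidon constant close to 1.

Several analogues of the problem have negative answers. This was shown for $B_h$-sets by Nešetřil, Rödl and Sales [14], and for progression-free sets by Reiher, Rödl and Sales [16]. We show that the original problem, which motivated these works, has a positive answer.

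### New results

**Theorem 1.** *There is an absolute constant C such that the following hold for every abelian group Γ and every Λ ⊆ Γ∖{0}.*

*(a) If Λ satisfies (P<sub>δ</sub>), then Λ is a union of at most C/δ quasi-independent sets.*

*(b) If Λ is Sidon with constant S, then Λ is a union of at most CS² quasi-independent sets.*

*In particular, Λ is Sidon if and only if it is a finite union of quasi-independent sets.*

If δ is the best constant in (P<sub>δ</sub>), then at least 1/δ pieces are needed. So (a) determines the minimum number of pieces, for every Λ, up to an absolute factor. It is an approximate Rado–Horn theorem for quasi-independence; the exact analogue is false [7]. The exponent 2 in (b) cannot be lowered, because {1,…,N} has $S\le\sqrt N$ and its quasi-independent subsets have size O(log N).

**Theorem 2.** *If Γ is torsion-free and m ≥ 1, then (a) and (b) hold with m-independent pieces and a constant $C_m$ depending only on m. Consequently, for every η > 0, every Sidon set in Γ is a finite union of sets with Sidon constant at most 1+η.*

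### Method

We colour the set by a random resampling procedure, in the spirit of Moser and Tardos [13] and Harris and Srinivasan [9]. No local lemma hypothesis is available, and the analysis rests on two other ideas.

First, the *level* of an element is the number of times it has been resampled. From an offending relation we resample only the elements of one dominant level. The rest of the relation is then an error term of small entropy.

Second, the elements reaching a level depend on earlier random choices at that same level, so a direct first moment bound does not apply. We instead count relations in an independent random set that the procedure never sees. A switching argument transfers the bound back to the procedure.

Sections 2 and 3 contain this argument and already settle the qualitative problem. Section 4 gives the stated bounds.

## 2. Thin sets

Fix m ≥ 1. Let V ⊆ Γ be finite. For $x\in\mathbb Z^V$ put
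$$\sigma(x)=\sum_v x_vv,\qquad |x|=|\operatorname{supp}x|,\qquad \|x\|=\sum_v|x_v|.$$
For A ⊆ V, let $\mathcal B(A)$ be the set of vectors in $\{-m,\dots,m\}^V$ supported in A. A *relation* is a nonzero $x\in\mathcal B(V)$ with σ(x) = 0. Logarithms are natural.

Throughout, ε > 0 is small enough that
$$\lambda:=\log(1/\varepsilon)\ge10,\qquad 5000\,m^2\varepsilon\lambda\le1. \tag{1}$$
Call V *ε-thin* if
$$\sum_{x\in\mathcal B(A),\ \sigma(x)=g}\varepsilon^{3|x|}\le \exp(\varepsilon^5|A|)\qquad\text{for all }A\subseteq V,\ g\in\Gamma. \tag{2}$$

**Proposition 3.** *Every finite ε-thin set is a union of at most k(m,ε) m-independent sets, where k(m,ε) depends only on m and ε.*

As in Pisier's work, sums like (2) are estimated by Riesz products. Define
$$f_a=2\sum_{k=1}^m\operatorname{Re}\chi_{ka},\qquad Z(A)=\int\exp\Big(\varepsilon^3\sum_{a\in A}f_a\Big).$$
Since $|f_a|\le 2m$, we have $0\le1+\varepsilon^3f_a\le\exp(\varepsilon^3f_a)$. Hence
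$$\sum_{x\in\mathcal B(A),\ \sigma(x)=g}\varepsilon^{3|x|}=\int\overline{\chi_g}\prod_{a\in A}(1+\varepsilon^3f_a)\le Z(A). \tag{3}$$

*Remark.* Let Λ ⊆ Γ∖{0} be Sidon and take m = 1. Rudin's inequality (see [8, Lemma 1]) provides a constant K such that
$$\int\exp\Big(t\sum_{a\in A}\operatorname{Re}\chi_a\Big)\le\exp(Kt^2|A|)$$
for all real t and finite A ⊆ Λ. Thus $Z(A)\le\exp(4K\varepsilon^6|A|)$, and every finite subset of Λ is ε-thin once 4Kε ≤ 1. So Proposition 3 and compactness already solve Pisier's problem.

## 3. Proof of Proposition 3

Let V be a nonempty finite ε-thin set. Put
$$p=\varepsilon^5,\qquad q=\varepsilon^4,\qquad \kappa=\frac1{40m},\qquad r=\lceil\lambda/p\rceil+1.$$
Then
$$(1-p)^{r-1}\le\varepsilon,\qquad pr\le2\lambda. \tag{4}$$
Choose a positive integer T = T(m,ε) so large that
$$2m\sum_{d\ge T}2^{-d}(5\lambda+d\log4+1)\le\frac\lambda4,\qquad \sum_{d\ge T}2^{-d}\log(1+2\cdot4^d)\le p. \tag{5}$$
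We will partition V into at most rT m-independent sets. Fix a positive integer h with $2^h>|V|$.

### 3.1. The procedure

For each v ∈ V and 0 ≤ i < h, choose a random list $L_i(v)\subseteq[r]$. Each event $c\in L_i(v)$ has probability p, and all these events are independent.

A *state* is a function ℓ: V → {0,…,h}. We call ℓ(v) the *level* of v. In a given state, let $x^{(j)}$ denote the restriction of a vector x to the elements of level j.

For 0 ≤ i < h, a relation x is *i-dominant* in this state if all elements of its support have level congruent to i modulo T, and
$$|x^{(j)}|\le2^{\,j-i}\,|x^{(i)}|\qquad\text{for all }j. \tag{6}$$
In particular $x^{(i)}\neq0$.

A *conflict* is a triple (x,i,c) such that x is i-dominant and $c\in L_i(v)$ for every $v\in\operatorname{supp}x^{(i)}$. No condition is imposed on the lists of elements at other levels.

Fix deterministic linear orders on elements, on relations and on triples. Start with ℓ ≡ 0 and repeat the following step.

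1. If some v has ℓ(v) < h and $L_{\ell(v)}(v)=\varnothing$, raise the level of the first such v by one.
2. Otherwise, if there is a conflict, *resolve* the first conflict (x,i,c) by raising every element of $\operatorname{supp}x^{(i)}$ to level i+1.
3. Otherwise, stop.

Each move increases the sum of the levels, so the procedure stops.

Suppose that no element has level h at the end. Then all current lists are nonempty. Choose $c(v)\in L_{\ell(v)}(v)$ and give v the colour (ℓ(v) mod T, c(v)).

If a relation x had monochromatic support, it would be i-dominant for any i maximizing $2^{-i}|x^{(i)}|$. This would give a conflict. Hence all rT colour classes are m-independent.

Let $V_i$ be the set of elements whose final level is at least i, and put $N_i=\mathbb E|V_i|$. **It suffices to prove that $N_h<1$.**

The list $L_i(v)$ is consulted only while v has level i. Therefore
$$\text{the event } \{v\in V_i\} \text{ is independent of } L_i(v). \tag{7}$$

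Define
$$M=\max_{0\le j\le h}2^jN_j.$$
Fix 0 ≤ i < h and put $B=2^{-i}M$, so that
$$N_j\le2^{\,i-j}B\qquad(0\le j\le h). \tag{8}$$
We will show that $N_{i+1}\le B/4$.

### 3.2. An observer

Fix also c ∈ [r], and put
$$R=\{v\in V:c\in L_i(v)\}.$$
Let $\Phi_c$ be the set of elements raised by resolving conflicts of the form (x,i,c).

Let Q ⊆ V contain each element independently with probability q, independently of all the lists. We introduce an observer who knows R ∪ Q and watches the procedure without affecting it.

Initially no element is marked. In each successive state, before the procedure moves, the observer repeats the following action for as long as possible.

> Take the first relation x that is i-dominant in the current state, satisfies $\operatorname{supp}x^{(i)}\subseteq R\cup Q$, and has at most $\kappa|x^{(i)}|$ marked elements in $\operatorname{supp}x^{(i)}$. Record x together with its current decomposition $x=\sum_jx^{(j)}$. Mark all elements of $\operatorname{supp}x^{(i)}$.

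Marks are permanent. Each action marks a new element, so there are finitely many actions. Let $\Psi\subseteq V_i$ be the final set of marked elements.

**Lemma 4.** $|\Phi_c|\le\kappa^{-1}|\Psi\cap R|$.

*Proof.* Suppose the procedure is about to resolve (x,i,c). Then x is i-dominant and $\operatorname{supp}x^{(i)}\subseteq R$. Since the observer has finished acting in this state, more than a κ-fraction of $\operatorname{supp}x^{(i)}$ is marked. These supports partition $\Phi_c$, because an element leaves level i at most once. Summing over them proves the lemma. ∎

**Lemma 5 (switching).** $\mathbb E|\Psi\cap R|\le2\varepsilon\,\mathbb E|\Psi|+\varepsilon pN_i$.

*Proof.* Fix v ∈ V. Let ω denote all the random choices except the two that decide whether v ∈ R and whether v ∈ Q. Fix an ω for which $L_i(v)\setminus\{c\}\ne\varnothing$, and compare two runs:

- in run I, v ∈ R, and membership of v in Q is arbitrary;
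- in run II, v ∉ R and v ∈ Q.

We claim that if v is marked in run I, then it is marked in run II.

Suppose that in run I it is marked in the state reached after t steps. In that state v has level i. We show by induction that the first t steps of the two runs agree.

In a common state, the elements with empty current lists are the same in both runs, because $L_i(v)$ is nonempty in both. The conflicts of run II are exactly those of run I, with the triples (x,i,c) satisfying $v\in\operatorname{supp}x^{(i)}$ deleted. Run I resolves no such triple in its first t steps, since that would raise v above level i. So the two runs make the same move at each of these steps.

The observer's actions depend only on the states seen so far and on R ∪ Q. The latter set is the same in both runs. This proves the claim.

Let Ω be the set of those ω for which $L_i(v)\setminus\{c\}\ne\varnothing$ and v is marked in run II. By the claim and independence,
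$$\mathbb P\big(v\in\Psi\cap R,\ L_i(v)\ne\{c\}\big)\le p\,\mathbb P(\Omega),\qquad \mathbb P(v\in\Psi)\ge(1-p)q\,\mathbb P(\Omega).$$
Here $p/((1-p)q)\le2\varepsilon$. For the remaining case, (7) and (4) give
$$\mathbb P\big(v\in\Psi,\ L_i(v)=\{c\}\big)\le p(1-p)^{r-1}\,\mathbb P(v\in V_i)\le\varepsilon p\,\mathbb P(v\in V_i).$$
Combine these estimates and sum over v. ∎

### 3.3. The observer marks few elements

The next lemma is the only place where thinness is used.

**Lemma 6.** $\mathbb E|\Psi|\le6pB$.

*Proof.* Let J = {j : 0 ≤ j ≤ h, j ≡ i mod T}. For j ∈ J define
$$w_j=\begin{cases}5\lambda+d\log4,& j=i-d,\ d\ge0,\\ 4^{-d},& j=i+d,\ d>0.\end{cases}$$

*Step 1: adding up the recorded relations.* Let $x_1,\dots,x_n$ be the recorded relations, each with its recorded decomposition. Split $x_k^{(i)}$ into its part on the elements newly marked by the k-th action and its part on previously marked elements.

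Let y be the sum of the new parts, and let $z_i$ be the sum of the old parts. For j ∈ J∖{i}, put $z_j=\sum_kx_k^{(j)}$. The new parts have disjoint supports, so
$$y\in\mathcal B(V_i),\qquad \operatorname{supp}y=\Psi\subseteq R\cup Q,\qquad z_j\in\mathbb Z^{V_j},\qquad \sigma\Big(y+\sum_{j\in J}z_j\Big)=0.$$

At least half of each $\operatorname{supp}x_k^{(i)}$ is new, so $\sum_k|x_k^{(i)}|\le2|\Psi|$. The marking rule and (6) therefore give
$$\|z_i\|\le2m\kappa|\Psi|,\qquad \|z_j\|\le2m\,2^{\,j-i}|\Psi|\quad(j\ne i).$$
Every j ∈ J∖{i} has |j−i| ≥ T. By (5) and the choice of κ,
$$\sum_{j\in J}w_j\|z_j\|\le\Big(10m\kappa\lambda+2m\sum_{d\ge T}2^{-d}(5\lambda+d\log4+1)\Big)|\Psi|\le\frac\lambda2|\Psi|. \tag{9}$$

*Step 2: a weighted count.* Condition on all the lists. This fixes R and all the sets $V_j$, and it leaves the distribution of Q unchanged. Define
$$X=\sum\exp\Big(\lambda|y'|+\lambda|y''|-\sum_{j\in J}w_j\|u_j\|\Big).$$
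The sum runs over all $y'\in\mathcal B(V_i\setminus R)$, $y''\in\mathcal B(V_i\cap R)$ and $u_j\in\mathbb Z^{V_j}$ (j ∈ J) such that
$$\operatorname{supp}y'\subseteq Q,\qquad \sigma\Big(y'+y''+\sum_{j\in J}u_j\Big)=0.$$
Step 1 supplies one such term, with y′+y″ = y and $u_j=z_j$. By (9),
$$\log X\ge\frac\lambda2|\Psi|. \tag{10}$$

Now take the expectation over Q. Fixing y″ and the $u_j$ prescribes the value of σ(y′). Each y′ with this value has expected weight $(qe^\lambda)^{|y'|}=\varepsilon^{3|y'|}$. By (2), these weights sum to at most $\exp(p|V_i|)$. Summing freely over y″ and the $u_j$ gives
$$\mathbb E_QX\le \exp(p|V_i|)\,\Big(1+\frac{2m}\varepsilon\Big)^{|V_i\cap R|}\prod_{j\in J}\Big(1+\frac2{e^{w_j}-1}\Big)^{|V_j|}. \tag{11}$$

*Step 3: averaging over the lists.* By (1), $\log(1+2m/\varepsilon)\le2\lambda$. By (7), $\mathbb E|V_i\cap R|=pN_i$. Also
$$\log\Big(1+\frac2{e^{w_j}-1}\Big)\le\begin{cases}4p\,4^{-d},& j=i-d,\ d\ge0,\\ \log(1+2\cdot4^d),& j=i+d,\ d>0.\end{cases}$$
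Combine (10) and (11) with Jensen's inequality $\mathbb E_Q\log X\le\log\mathbb E_QX$, and then average over the lists. Using (8) and (5), we obtain
$$\begin{aligned}
\frac\lambda2\,\mathbb E|\Psi|&\le pB+2\lambda pB+4pB\sum_{d\ge0}2^{-d}+B\sum_{d\ge T}2^{-d}\log(1+2\cdot4^d)\\
&\le(2\lambda+10)pB\le3\lambda pB.
\end{aligned}$$
This proves the lemma. ∎

### 3.4. Conclusion

Lemmas 4, 5 and 6 give
$$\mathbb E|\Phi_c|\le40m\,(12\varepsilon pB+\varepsilon pB)=520\,m\varepsilon pB.$$
An element leaves level i either through a conflict or because its list is empty. By (7) and (4), the expected number leaving for the second reason is at most $\varepsilon N_i$. Summing over c ∈ [r] and using (4) and (1),
$$N_{i+1}\le\varepsilon B+520\,m\varepsilon\,prB\le(\varepsilon+1040\,m\varepsilon\lambda)B\le B/4.$$

Thus $2^{i+1}N_{i+1}\le M/2$ for every 0 ≤ i < h. Since M > 0, the maximum defining M must be attained at j = 0. Hence M = |V|, and
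$$N_h\le2^{-h}|V|<1.$$
This proves Proposition 3. ∎

## 4. The number of pieces

From now on, assume that m = 1 or that Γ is torsion-free. Fix ε = ε(m) satisfying (1), independently of δ and S. We show that every finite subset of Λ splits into $O_m(1/\delta)$, respectively $O_m(S^2)$, ε-thin sets.

### 4.1. Three lemmas

The first lemma adapts Haxell's alternating tree argument [10]. For a hypergraph with nonempty edges and a vertex set W, put
$$N(W)=\{v:\ \text{some edge } e\ni v \text{ satisfies } e\setminus\{v\}\subseteq W\}.$$
A colouring is *proper* if no edge is monochromatic.

**Lemma 7.** *Suppose a finite hypergraph satisfies |N(W)| ≤ D|W| for every W. Then it has a proper colouring with n colours for every integer n ≥ 2(D+1).*

*Proof.* The hypothesis passes to induced subhypergraphs. Fix a vertex $v_0$. By induction, the other vertices have a proper colouring, with classes $A_1,\dots,A_n$.

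For any such colouring we define a *search*. It maintains sets U and $W_1,\dots,W_n$, starting with $U=\{v_0\}$ and all $W_c$ empty.

- A *proposal* is a pair (u,c) with $u\in U\setminus(W_c\cup N(W_c))$.
- Its *obstacles* are the edges e with $u\in e\subseteq A_c\cup W_c\cup\{u\}$.

In each round, choose a proposal (u,c). If it has no obstacle, the search ends. Otherwise choose an obstacle e, and add its vertices to both U and $W_c$.

The inclusions $U\cap A_c\subseteq W_c\subseteq U$ hold throughout. In a nonfinal round, the set $Y=e\setminus(W_c\cup\{u\})$ is nonempty, because $u\notin N(W_c)$, and it lies in $A_c\setminus U$. So U grows by |Y|, while $W_c$ grows by |Y|+1 ≤ 2|Y|.

It follows that $\sum_c|W_c|<2|U|$ at all times. Hence some c satisfies
$$|W_c\cup N(W_c)|<2(D+1)|U|/n\le|U|,$$
and a proposal always exists. As U grows strictly, every partial search can be completed.

The *signature* of a search is the sequence of the numbers of obstacles to its successive proposals. Its last entry is its only zero. Choose the colouring and the search so that the signature is lexicographically least, and let (u,c) be the last proposal. Giving u the colour c keeps the colouring proper. If $u=v_0$, we are done.

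Otherwise, u entered U in some earlier round k, through an obstacle $e_k$ to a proposal $(u_k,c_k)$. Then $u\in A_{c_k}$. Also $c\ne c_k$, because u belongs to $W_{c_k}$ from that round on.

Recolour u with c. Repeat the first k−1 rounds and the k-th proposal. This is legitimate, since the obstacles chosen before round k do not contain u.

None of these k proposals acquires a new obstacle. A new obstacle would belong to a proposal of colour c and would contain u. It would lie in $A_c\cup W_c\cup\{u\}$, where $A_c$ is the original class and $W_c$ is taken at the end of the original search. It would thus have been an obstacle to (u,c).

On the other hand, $e_k$ is no longer an obstacle in round k. Completing the new search gives a smaller signature, a contradiction. ∎

The second lemma is a case of Ginibre's inequality [6]. We include a proof valid for every Γ.

**Lemma 8.** *Let $b,b_1,\dots,b_k\in\Gamma$ and $t_1,\dots,t_k\ge0$. The mean of $\operatorname{Re}\chi_b$ under the probability density proportional to $\exp(\sum_lt_l\operatorname{Re}\chi_{b_l})$ is nondecreasing in each $t_l$.*

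*Proof.* Write $\rho_a=\operatorname{Re}\chi_a$. The derivative in $t_l$ is the covariance of $\rho_b$ and $\rho_{b_l}$. This is a positive multiple of
$$\iint(\rho_b(\xi)-\rho_b(\zeta))(\rho_{b_l}(\xi)-\rho_{b_l}(\zeta))\exp\Big(\sum_jt_j(\rho_{b_j}(\xi)+\rho_{b_j}(\zeta))\Big)\,d\xi\,d\zeta.$$
After expanding the exponential, it suffices to show that
$$\mathcal I=\iint\prod_{j=1}^n\big(\rho_{a_j}(\xi)+s_j\rho_{a_j}(\zeta)\big)\,d\xi\,d\zeta\ge0$$
for all $a_j\in\Gamma$ and $s_j\in\{\pm1\}$.

For $u\in\{\pm1\}^n$ put $\pi(u)=\prod_{j:\,s_j=-1}u_j$. The integrand equals
$$2^{-n}\sum_{u,v\in\{\pm1\}^n}\pi(u)\pi(v)\prod_j\chi_{a_j}(\xi)^{(u_j+v_j)/2}\chi_{a_j}(\zeta)^{(u_j-v_j)/2}.$$
Let $\mathcal L=\{x\in\mathbb Z^n:\sum x_ja_j=0\}$. A term survives integration exactly when both $(u+v)/2$ and $(u-v)/2$ lie in $\mathcal L$. Equivalently, $u,v\in\mathcal L$ and $u-v\in2\mathcal L$. Hence
$$\mathcal I=2^{-n}\sum_{E\in\mathcal L/2\mathcal L}\Big(\sum_{u\in E\cap\{\pm1\}^n}\pi(u)\Big)^2\ge0.\qquad∎$$

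The third lemma is a form of Rudin's inequality.

**Lemma 9.** *Let I ⊆ Γ be finite. Suppose either that I is quasi-independent and K = 1, or that I has Sidon constant at most S and K = S². Then, for all real t,*
$$\int\exp\Big(t\sum_{a\in I}f_a\Big)\le4\exp(4m^2Kt^2|I|).$$

*Proof.* Multiplication by k is injective on Γ for 1 ≤ k ≤ m. So $(\chi_{ka})_{a\in I}$ has the same mixed moments as $(\chi_a)_{a\in I}$, and hence the same distribution. By Hölder's inequality, it suffices to prove that for all real t,
$$\int\exp\Big(t\sum_{a\in I}\operatorname{Re}\chi_a\Big)\le4\exp(Kt^2|I|). \tag{12}$$

If I is quasi-independent, convexity bounds the left side by
$$\int\prod_{a\in I}(\cosh t+\sinh t\,\operatorname{Re}\chi_a)=(\cosh t)^{|I|}\le e^{t^2|I|/2}.$$

In the Sidon case, fix signs $s\in\{\pm1\}^I$ and put $F_s=\sum_a s_a\chi_a$. By the Hahn–Banach theorem there is a measure μ on G of norm at most S with $\int\chi_a\,d\mu=s_a$ for a ∈ I. Write dμ = θ dν, where ν is a probability measure and |θ| ≤ S. Then
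$$\sum_a\chi_a(\xi)=\int\theta(\zeta)F_s(\xi+\zeta)\,d\nu(\zeta).$$
By Jensen's inequality and translation invariance, the left side of (12) is at most
$$\max_{|z|\le S}\int\exp\big(t\operatorname{Re}(zF_s)\big)\le\sum_{z=(\pm1\pm \sqrt{-1})S}\ \int\exp\big(t\operatorname{Re}(zF_s)\big).$$
The last inequality uses convexity in z. Averaging over s bounds each of the four terms by $\exp(S^2t^2|I|)$. ∎

### 4.2. Proof of Theorems 1 and 2

In case (a), put K = 1. In case (b), put K = S² and δ = 1. In both cases, every finite A ⊆ Λ has a subset I of size at least δ|A| satisfying the conclusion of Lemma 9.

Let V ⊆ Λ be finite. Call A ⊆ V *dense* if $\log Z(A)>\varepsilon^5|A|$. The empty set is not dense. Consider the hypergraph on V whose edges are the minimal dense sets. By (3), every subset of V containing no edge is ε-thin. We verify the hypothesis of Lemma 7 for this hypergraph.

For W ⊆ V, let $\langle\cdot\rangle_W$ denote the mean under the density
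$$Z(W)^{-1}\exp\Big(\varepsilon^3\sum_{a\in W}f_a\Big).$$
This density is at most $\exp(4m\varepsilon^3|W|)\le\exp(|W|)$.

Let e be an edge and let v ∈ e. Use the minimality of e and the inequality $\exp(u)\le1+u+u^2$ for |u| ≤ 1. We get
$$\varepsilon^5<\log\frac{Z(e)}{Z(e\setminus\{v\})}=\log\big\langle\exp(\varepsilon^3f_v)\big\rangle_{e\setminus\{v\}}\le\varepsilon^3\langle f_v\rangle_{e\setminus\{v\}}+4m^2\varepsilon^6.$$
By (1), this gives $\langle f_v\rangle_{e\setminus\{v\}}\ge\alpha$, where $\alpha=\varepsilon^2/2$. Lemma 8 now yields
$$\langle f_v\rangle_W\ge\alpha\qquad\text{for all }v\in N(W). \tag{13}$$
Since kv ≠ 0 for 1 ≤ k ≤ m, we have $\langle f_v\rangle_\varnothing=0$. Hence N(∅) = ∅.

For nonempty W we argue as in Chang's lemma [3]. Choose I ⊆ N(W) with |I| ≥ δ|N(W)| to which Lemma 9 applies. For t > 0, (13) and Jensen's inequality give
$$\exp(t\alpha|I|)\le\Big\langle\exp\Big(t\sum_{a\in I}f_a\Big)\Big\rangle_W\le4\exp\big(|W|+4m^2Kt^2|I|\big).$$
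Taking $t=\alpha/(8m^2K)$, we find
$$\frac{\alpha^2|I|}{16m^2K}\le|W|+\log4\le3|W|.$$
Therefore |N(W)| ≤ D|W| for every W, with
$$D=192\,m^2\varepsilon^{-4}K/\delta.$$

Lemma 7 partitions V into at most ⌈2(D+1)⌉ ε-thin sets. Proposition 3 partitions each of them into at most k(m,ε) m-independent sets. Since ε depends only on m, the total number of pieces is at most $C_mK/\delta$.

This bound does not depend on V, and every relation has finite support. By compactness of the space of colourings with a fixed finite palette, the same bound holds for Λ. This proves Theorem 1 and the first assertion of Theorem 2.

For the last assertion, we recall the standard Riesz product argument (compare [8]) showing that an (n+1)-independent set has Sidon constant at most 1+1/n. Let A be a finite subset of such a set. Given coefficients $c_a$, choose unimodular $\omega_a$ with $\omega_ac_a=|c_a|$, and put
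$$P=\prod_{a\in A}\ \sum_{|k|\le n}\Big(1-\frac{|k|}{n+1}\Big)(\overline{\omega_a}\chi_a)^k.$$
This is a product of Fejér kernels, so P ≥ 0. By (n+1)-independence, $\int P=1$ and $\int P\chi_a=\frac n{n+1}\omega_a$ for a ∈ A. Hence
$$\frac n{n+1}\sum_a|c_a|=\int P\sum_ac_a\chi_a\le\Big\|\sum_ac_a\chi_a\Big\|_\infty.$$
Now take n ≥ 1/η and apply the first assertion with m = n+1. If the Sidon set contains 0, use {0} as one further piece. ∎
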